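\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\U}{\mathcal U}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CK}{\mathcal K}
\newcommand{\CO}{\mathcal O}
\newcommand{\CF}{\mathcal F}
\newcommand{\sH}{\mathscr H}
\newcommand{\sT}{\mathscr T}
\newcommand{\sM}{\mathscr M}
\newcommand{\sN}{\mathscr N}
\newcommand{\sfS}{\mathsf S}
\newcommand{\WL}{W(\Lambda)}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\CohG}{\mathrm{Coh}_\Lambda(\CK(G))}
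\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Harish-Chandra cells: counting and structure]
{Harish-Chandra cells of real reductive groups: counting and structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{22E46, 22E47, 17B35}
\keywords{Coherent continuation, Harish-Chandra cell, Harish-Chandra bimodule,
primitive ideal, special representation, special unipotent representation}

\begin{abstract}
Let $G$ be a real reductive group in Harish-Chandra's class, linear or not.
Barbasch, Ma, Sun and Zhu bounded the number of irreducible representations of
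$G$ with prescribed infinitesimal character and complex associated variety in a
prescribed closed set. They showed that the bound is attained for linear and
metaplectic groups when the integral Weyl group has no factor of type $F_4$ or
$E$. We show that it is always attained, by proving their conjecture on
Harish-Chandra cells in full. More precisely, we count the members of any
Harish-Chandra cell whose annihilator is any given primitive ideal. We also
show that every cell representation contains its special representation exactly
once, and that the Gelfand--Kirillov dimension is strictly monotone in the cell
order. Finally, for rational infinitesimal characters and non-exceptional
double cells, we describe each Harish-Chandra cell by a subgroup of Lusztig's
finite group and a $2$-cocycle on it.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and goals}
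Let $G$ be a real reductive group in Harish-Chandra's class. Its irreducible
representations with a fixed regular infinitesimal character form a basis of a
representation of the integral Weyl group, the coherent continuation
representation. This basis is partitioned into Harish-Chandra cells
\cite{BV83b,Vo82}. The Weyl group representation can be computed from the
Cartan subgroups of $G$, without knowledge of irreducible characters
\cite[Theorem 4.5]{BMSZ}. It is therefore a natural tool for counting
representations with large annihilators, such as the special unipotent
representations of \cite{BV85}.

The general counting theorem of Barbasch, Ma, Sun and Zhu
\cite[Theorem 2.1]{BMSZ} is an upper bound, valid for all $G$. They prove that
it is an equality under two assumptions: the integral Weyl group has no simple
factor of type $F_4$, $E_6$, $E_7$ or $E_8$, and $G$ is linear or a real
metaplectic group. What is missing in general is their Conjecture 4.14, which
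they trace to Vogan \cite[p.~1055]{Vo82}. It says that all irreducible
constituents of a Harish-Chandra cell representation lie in the double cell
determined by the annihilators.

This was known for complex groups \cite[Section 3]{BV85} and unitary groups
\cite{BV83b,Bo}. It is asserted for linear groups in \cite{Mc}, by an argument
which the authors of \cite{BMSZ} consider insufficient. For linear exceptional
groups, cells can be examined by computer \cite{Bi}. The proof in \cite{BMSZ}
rests on Vogan duality and on type-by-type results about generalized
$\tau$-invariants, and these account for the two assumptions. It is also
pointed out in \cite[Remark 4.16]{BMSZ} that \cite[Corollary 14.11]{Vo82}
depends on a strict monotonicity of Gelfand--Kirillov dimension for which no
proof was available.

This paper has three goals.
\begin{enumerate}[label=(\alph*)]
\item We prove the conjecture and the counting equality for every $G$. We also
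refine the count to a single, arbitrary primitive ideal and a single cell.
\item We prove the strict monotonicity just mentioned, and show that the special
representation has multiplicity one in every cell representation.
\item We describe Harish-Chandra cells and their representations in terms of
Lusztig's finite groups.
\end{enumerate}
The results in (a) and (b) carry no hypothesis. Those in (c) carry two, stated
in Section \ref{sec:mainstructure}.

\subsection{Approach}
In \cite{BMSZ} the coherent continuation representation is embedded, following
Casian \cite{Ca}, into representations built from highest weight modules. We
construct maps in the opposite direction. Let $\pi$ be an irreducible
Harish-Chandra module with annihilator $I$. The Harish-Chandra bimodules killed
on the right by $I$ realize the left cell representation $V_I$. The functor
$B\mapsto B\otimes_{\U(\g)}\pi$ on these bimodules is only right exact, but
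Goldie's theorem shows that it is exact modulo modules of smaller dimension.
It therefore induces a Weyl group map from $V_I$ to the cell representation
containing $\pi$. The maps attached to different $\pi$ are linearly
independent. Since the $V_I$ add up to the regular representation, a dimension
count shows that they span the space of all such maps. This gives (a), with no
duality and no case analysis.

Several ideas are borrowed. For complex groups, our formula amounts to
Lusztig's formula for the intertwining number of two left cell representations
\cite[Chapter 12]{Lu84}. Losev and Ostrik \cite{LO} used the action of
Harish-Chandra bimodules to count finite-dimensional modules over $W$-algebras,
and their Lemma 3.4 is an analogue of our formula for semisimple module
categories. The suggestion to treat Harish-Chandra modules in a similar way is
due to Bezrukavnikov, and is recorded in \cite[Sections 1 and 4.3]{Os14b}. For
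(b) we apply the Perron--Frobenius theorem to the maps above. Its use in
detecting special representations is due to Kildetoft and Mazorchuk \cite{KM}
and Lusztig \cite{Lu18}, and our monotonicity argument is modelled on the
vanishing of discrete extensions in \cite[Section 3]{MMM}. For (c) we rely on
the description of the tensor categories of double cells by Bezrukavnikov,
Finkelberg and Ostrik \cite{BFO09,BFO12}.

\subsection{Organization}
Section \ref{sec:main} states the results. Section \ref{sec:bimod} collects
facts on Harish-Chandra bimodules and proves the exactness statement.
Section \ref{sec:cells} treats Harish-Chandra cells at a regular infinitesimal
character, and Section \ref{sec:counting} deduces the counting theorems.
Section \ref{sec:structure} contains the description by finite groups; nothing
before it depends on tensor categories.

\section{The main results}\label{sec:main}

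\subsection{Notation}\label{sec:notation}
We largely follow \cite{BMSZ}. Let $\g$ be the complexified Lie algebra of $G$,
with enveloping algebra $\U$, universal Cartan subalgebra $\h$, Weyl group $W$
and inner automorphism group $\Ad(\g)$. Fix a coset $\Lambda\subset\h^*$ of the
root lattice. Its stabilizer $\WL$ in $W$ is the integral Weyl group. A weight
is \emph{dominant} if no positive coroot takes a negative integer value on it.
Fix a regular dominant $\lambda\in\Lambda$. For $\nu\in\h^*$, let $W_\nu$ be its
stabilizer in $W$, let $M(\nu)$ and $L(\nu)$ be the Verma module and the simple
module of highest weight $\nu-\rho$, and let $\Prim_\nu$ be the set of primitive
ideals of $\U$ with infinitesimal character $\nu$. Grothendieck groups have
complex coefficients.

We recall the theory of Duflo, Joseph, Barbasch and Vogan; see
\cite[Section 3]{BMSZ}. The map $w\mapsto I_w:=\Ann L(w\lambda)$ from $\WL$ to
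$\Prim_\lambda$ is onto, and its fibres are the left cells of $\WL$. Let $V_I$
be the representation of $\WL$ carried by the left cell over $I$, normalized so
that the cell $\{1\}$ carries $\sgn$. A double cell $\CD\subset\WL$ is stable
under inversion. Put $\Prim_\CD:=\{I_w\mid w\in\CD\}$. The Goldie rank
polynomials of these ideals span a special representation $\sigma_\CD$, and
\begin{equation}\label{eq:family}
 \bigoplus_{I\in\Prim_\CD}V_I\cong
 \bigoplus_{\sigma\approx\sigma_\CD}\sigma^{\oplus\dim\sigma},
\end{equation}
where $\approx$ is the relation of lying in the same double cell of
$\Irr(\WL)$. All ideals in $\Prim_\CD$ have the same associated variety, the
closure of a nilpotent orbit $\CO_\CD$. For dominant $\nu\in\Lambda$, the
translation principle gives an injection
$\Prim_\nu\to\Prim_\lambda$, $I\mapsto I^\natural$, and we put
$V_I:=V_{I^\natural}$.

Let $\Irr(G)$ be the set of classes of irreducible Casselman--Wallach
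representations of $G$, and let $\CK(G)$ be their Grothendieck group. Let
$\CohG$ be the $\WL$-representation of coherent families on $\Lambda$.
Evaluation at $\lambda$ identifies it with the span of the irreducible
representations of infinitesimal character $\lambda$. The families
corresponding to these irreducibles are called \emph{basal}. For a set $\mathcal
S$ of basal elements, $\la\mathcal S\ra$ is the smallest subrepresentation that
contains $\mathcal S$ and is spanned by basal elements. The
\emph{Harish-Chandra cells} are the classes of the relation
$\la\Psi\ra=\la\Psi'\ra$. The cell representation $V(\CC)$ of a cell $\CC$ is
the quotient of $\la\CC\ra$ by the span of its basal elements outside $\CC$.
Thus
\begin{equation}\label{eq:sumcells}
 \CohG\cong\bigoplus_{\CC}V(\CC).
\end{equation}
The ideals $\Ann\Psi(\lambda)$ with $\Psi\in\CC$ lie in a single set
$\Prim_\CD$ (\cite[Lemma 4.12]{BMSZ}, or Proposition \ref{prop:phi} below). We
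then say that $\CC$ is \emph{attached to} $\CD$.

\subsection{Counting irreducible representations}
Let $\sfS$ be a closed $\Ad(\g)$-stable subset of the nilpotent cone in $\g^*$.
Let $\Irr_{\nu,\sfS}(G)$ be the set of $\pi\in\Irr(G)$ of infinitesimal
character $\nu$ whose annihilator has associated variety in $\sfS$. Put
\[
 \Irr_\sfS(\WL):=\{\sigma\in\Irr(\WL)\mid \sigma\approx\sigma_\CD
 \text{ for some $\CD$ with }\CO_\CD\subset\sfS\}.
\]
Brackets $[\ :\ ]$ denote multiplicities.

\begin{thm}\label{thm:count}
For every $G$ in Harish-Chandra's class, every $\nu\in\Lambda$ and every $\sfS$,
\[
 \sharp\Irr_{\nu,\sfS}(G)=\sum_{\sigma\in\Irr_\sfS(\WL)}
 [1_{W_\nu}:\sigma]\cdot[\sigma:\CohG].
\]
\end{thm}

The representations can in fact be counted one annihilator at a time.

\begin{thm}\label{thm:ideal}
Let $\nu\in\Lambda$ be dominant and let $I\in\Prim_\nu$. For every
Harish-Chandra cell $\CC$,
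\[
 \sharp\{\Psi\in\CC\mid\Ann\Psi(\nu)=I\}=\dim\Hom_{\WL}(V_I,V(\CC)).
\]
Consequently,
\[
 \sharp\{\pi\in\Irr(G)\mid\Ann\pi=I\}=\dim\Hom_{\WL}(V_I,\CohG).
\]
\end{thm}

Let ${}^L\mathscr C_\nu$ be the set of irreducible constituents of
$(J_{W_\nu}^{\WL}\sgn)\otimes\sgn$, where $J$ is Lusztig's truncated induction.

\begin{cor}\label{cor:unip}
For every $G$ and every $\nu\in\Lambda$, the number of $\pi\in\Irr(G)$
annihilated by the maximal ideal of infinitesimal character $\nu$ is
$\sum_{\sigma\in{}^L\mathscr C_\nu}[\sigma:\CohG]$.
\end{cor}

This counts the special unipotent representations attached to any nilpotent
orbit in the dual Lie algebra, for classical and exceptional groups alike.

\subsection{Harish-Chandra cells}

\begin{thm}\label{thm:cells}
Let $\CC$ be a Harish-Chandra cell attached to $\CD$.
\begin{enumerate}[label=(\alph*)]
\item Every irreducible constituent $\sigma$ of $V(\CC)$ satisfies
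$\sigma\approx\sigma_\CD$.
\item $[\sigma_\CD:V(\CC)]=1$.
\item Every ideal in $\Prim_\CD$ equals $\Ann\Psi(\lambda)$ for some
$\Psi\in\CC$.
\item If $\Psi\in\CC$ and $\Psi'$ is a basal element with
$\la\Psi'\ra\subsetneq\la\Psi\ra$, then $\Psi'(\lambda)$ has strictly smaller
Gelfand--Kirillov dimension than $\Psi(\lambda)$.
\end{enumerate}
\end{thm}

Part (a) is \cite[Conjecture 4.14]{BMSZ}. Part (c) implies
\cite[Hypothesis 4.15]{BMSZ}, because the $\tau$-invariant depends only on the
annihilator. Part (d) is the statement discussed in \cite[Remark 4.16]{BMSZ}.
Parts (a) and (b), with \eqref{eq:sumcells}, also count the cells themselves.

\begin{cor}
The number of Harish-Chandra cells attached to $\CD$ is $[\sigma_\CD:\CohG]$.
\end{cor}

\subsection{The cell representations}\label{sec:mainstructure}
In this subsection we make two assumptions:
\begin{itemize}
\item $\lambda$ is \emph{rational}, that is, it takes rational values on all
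coroots;
\item $\CD$ is \emph{not exceptional}, that is, no tensor factor of
$\sigma_\CD$ is a representation of $W(E_7)$ of dimension $512$ or of $W(E_8)$
of dimension $4096$.
\end{itemize}
They are needed only in order to quote Theorem \ref{thm:BFO}.

Let $\Gamma$ be the finite group that Lusztig \cite[Chapter 4]{Lu84} attaches to
the double cell of $\sigma_\CD$. In Section \ref{sec:tensor} we recall a finite
$\Gamma$-set $Y$ whose orbits $Y_I$ are indexed by the $I\in\Prim_\CD$. We also
recall a labelling of the representations $\sigma\approx\sigma_\CD$ by certain
conjugacy classes of pairs $(x,\eta)$, with $x\in\Gamma$ and
$\eta\in\Irr(Z_\Gamma(x))$. These data depend only on $\g$, $\lambda$ and $\CD$.
For a subgroup $H\subset\Gamma$, a $2$-cocycle $\psi\colon H\times
H\to\C^\times$ and $h\in H$, define a character of $Z_H(h)$ by
$\psi_h(g):=\psi(g,h)/\psi(h,g)$.

\begin{thm}\label{thm:structure}
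Under the two assumptions above, every Harish-Chandra cell $\CC$ attached to
$\CD$ gives rise to a subgroup $H\subset\Gamma$ and a $2$-cocycle $\psi$ on $H$
with the following properties.
\begin{enumerate}[label=(\alph*)]
\item For $I\in\Prim_\CD$, the $\Psi\in\CC$ with $\Ann\Psi(\lambda)=I$
correspond bijectively to the $H$-conjugacy classes of pairs $(y,\xi)$, where
$y\in Y_I$ and $\xi$ is an irreducible $\psi$-projective representation of the
stabilizer $H_y$.
\item If $\sigma$ has label $(x,\eta)$, then
\[
 [\sigma:V(\CC)]=\sum_h\,[\psi_h:\eta^h|_{Z_H(h)}].
\]
Here $h$ runs over representatives of the conjugacy classes of $H$ that are
$\Gamma$-conjugate to $x$, and $(h,\eta^h)$ is a $\Gamma$-conjugate of
$(x,\eta)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:classical}
Suppose that $\lambda$ is rational and all simple factors of $\WL$ are of
classical type. Let $\CC$ be attached to $\CD$. Then $V(\CC)$ is multiplicity
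free, and for each $I\in\Prim_\CD$ the number of $\Psi\in\CC$ with
$\Ann\Psi(\lambda)=I$ is a power of $2$.
\end{cor}

For linear classical groups, compare McGovern \cite{Mc}. We do not determine
which pairs $(H,\psi)$ occur for a given $G$.

\section{Generalities on Harish-Chandra bimodules}\label{sec:bimod}

Fix a maximal compact subgroup $K$ of $G$. From now on we replace
Casselman--Wallach representations by their $(\g,K)$-modules, which does not
change annihilators. As $K$ acts on $\g$ through $\Ad(\g)$, the annihilator of
an irreducible $(\g,K)$-module is primitive.

For a left $\U$-module $X$ put
\[
 d(X):=\GK(\U/\Ann X),
\]
with $d(0)=-\infty$. This is the dimension of the associated variety of $\Ann
X$. For a Harish-Chandra module it is twice the Gelfand--Kirillov dimension of
the module \cite{Vo78}. We use the following standard facts \cite{BK,Ja}.
\begin{itemize}
\item If $X'\subset X$, then $d(X)=\max(d(X'),d(X/X'))$.
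\item If $F$ is a finite-dimensional $\g$-module, then $d(F\otimes X)\le d(X)$.
\item If $I$ is prime and $J\supsetneq I$, then $d(\U/J)<d(\U/I)$.
\end{itemize}

\subsection{Wall-crossing functors}
By a \emph{Harish-Chandra bimodule} we mean a finitely generated $\U$-bimodule
whose adjoint action is locally finite and integrates to $\Ad(\g)$. Such a
bimodule $B$ is generated on either side by a finite-dimensional
$\Ad(\g)$-stable subspace $F$. If $BI=0$ for an ideal $I$, we get a surjection
of bimodules
\begin{equation}\label{eq:cover}
 F\otimes(\U/I)\twoheadrightarrow B,
\end{equation}
whose source is free as a right $\U/I$-module. If $X$ is a $(\g,K)$-module of
finite length, then so is $B\otimes_\U X$, with $K$ acting diagonally. Indeed it
is a quotient of $F\otimes X$.

For a simple reflection $s$ of $\WL$, let $\theta_s$ be the functor of
translation to the $s$-wall and back, on $\g$-modules of generalized
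infinitesimal character $\lambda$. It is the direct summand of a functor
$E^*\otimes E\otimes(-)$ obtained by projecting, after each tensor product, to a
generalized infinitesimal character. Since $E^*\otimes E$ is a representation of
$\Ad(\g)$, the functor $\theta_s$ acts on $(\g,K)$-modules. It also acts on
Harish-Chandra bimodules through the left action, and by construction
\begin{equation}\label{eq:commute}
 \theta_s(B\otimes_\U X)\cong(\theta_sB)\otimes_\U X .
\end{equation}
On the Grothendieck groups of $(\g,K)$-modules and of highest weight modules,
$\theta_s$ acts as $1+s$. See \cite[Section 7.3]{Vo81} and the proof of
\cite[Lemma 4.8]{BMSZ}.

\subsection{Bimodules and left cell representations}
Let $\sH$ be the category of Harish-Chandra bimodules with infinitesimal
character $\lambda$ on the right and generalized infinitesimal character
$\lambda$ on the left. We need the following results of Bernstein--Gelfand and
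Joseph; see \cite[Theorem 5.9]{BG}, \cite[Kapitel 6 and 7]{Ja}, or the summary
in \cite[Section 2.1]{BL}.

\begin{thm}\label{thm:BG}
The functor $B\mapsto B\otimes_\U M(\lambda)$ is an equivalence from $\sH$ to
the block of category $\mathcal O$ with simple objects $L(w\lambda)$,
$w\in\WL$. The simple bimodule $B_w$ corresponding to $L(w\lambda)$ has left
annihilator $I_w$ and right annihilator $I_{w^{-1}}$.
\end{thm}

By \eqref{eq:commute}, the operators $\theta_s-1$ define an action of $\WL$ on
the Grothendieck group $\CK(\sH)$. It is the regular representation, because
$\WL$ permutes the classes of the Verma modules simply transitively.

For $I\in\Prim_\lambda$, let $\sH_I$ be the full subcategory of those $B\in\sH$
with $BI=0$. It is stable under subquotients and under the $\theta_s$. Its
simple objects are the $B_w$ with $I_{w^{-1}}\supset I$. The quotient of
$\CK(\sH_I)$ by the span of the $B_w$ with $I_{w^{-1}}\supsetneq I$ is the
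representation carried by the right cell $\{w\mid I_{w^{-1}}=I\}$. Inversion
identifies it with $V_I$. From now on $V_I$ denotes this quotient, with the
basis
\[
 \{B_w\mid I_{w^{-1}}=I\}.
\]
Let $e_I\in V_I$ be the class of the bimodule $\U/I$. Refining the inclusion
order on $\Prim_\lambda$ to a total order gives a filtration of $\CK(\sH)$ with
quotients $V_I$. Hence
\begin{equation}\label{eq:regular}
 \bigoplus_{I\in\Prim_\lambda}V_I\cong\C[\WL].
\end{equation}
Since $w$ and $w^{-1}$ lie in the same double cell, we also have
\begin{equation}\label{eq:leftright}
 d(B_w)=d(\U/I_w)=d(\U/I_{w^{-1}}).
\end{equation}

\subsection{Exactness modulo modules of smaller dimension}

\begin{prop}\label{prop:tor}
Let $I\in\Prim_\lambda$, $A:=\U/I$ and $d:=d(A)$. For every $B\in\sH_I$ and
every left $A$-module $X$,
\[
 d\bigl(\Tor_1^A(B,X)\bigr)<d .
\]
Consequently, for every monomorphism $B'\to B$ in $\sH_I$, the kernel $N$ of
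$B'\otimes_\U X\to B\otimes_\U X$ satisfies $d(N)<d$.
\end{prop}

\begin{proof}
The left action of $\U$ on $B$ is by endomorphisms of the right $A$-module $B$,
and this defines its action on $\Tor$. The long exact sequence for $\Tor$ is
therefore $\U$-linear. It shows that the second assertion follows from the
first, and that it suffices to prove the first for $B$ simple.

If the right annihilator of $B$ strictly contains $I$, then $d(B)<d$ by
\eqref{eq:leftright}. The left annihilator of $B$ kills $\Tor_1^A(B,X)$, so we
are done. Assume now that $B$ is a faithful right module over the prime
Noetherian ring $A$.

The right torsion submodule of $B$ is a sub-bimodule. If it were all of $B$,
one regular element of $A$ would kill a finite set of left generators of $B$,
and hence all of $B$. So $B$ is a finitely generated torsion-free right
$A$-module. It therefore embeds in a free right $A$-module
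\cite[Proposition 3.4.3]{MR}.

Let $\mathcal E$ be the endomorphism algebra of the right $A$-module $B$. Let
$\mathcal P\subset\mathcal E$ be the two-sided ideal of endomorphisms that factor
through a finitely generated free right $A$-module. Choose a surjection $A^n\to
B$. We make three observations.
\begin{enumerate}[label=(\roman*)]
\item $\GK\mathcal E\le d$. Indeed, every endomorphism of $B$ lifts to $A^n$, so
$\mathcal E$ is a quotient of a subalgebra of the matrix algebra $M_n(A)$.
\item $\mathcal E$ is left Noetherian. Indeed, as a left $\U$-module it embeds in
$\Hom_A(A^n,B)=B^n$, which is finitely generated.
\item $\mathcal E$ is prime and $\mathcal P\ne0$. To see this, let
$f,g\in\mathcal E$ be nonzero. Since $B$ embeds in a free module, there are
$b,b'\in B$ and $\alpha,\beta\in\Hom_A(B,A)$ with $\alpha(fb')\ne0$ and
$\beta(gb)\ne0$. Since $A$ is prime, $\alpha(fb')\,a\,\beta(gb)\ne0$ for some
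$a\in A$. The map $p\colon z\mapsto b'a\beta(z)$ lies in $\mathcal P$, and
$\alpha(fpg(b))\ne0$. Thus $fpg\ne0$.
\end{enumerate}
By (ii), (iii) and Goldie's theorem, $\mathcal P$ contains a regular element of
$\mathcal E$. By \cite[Proposition 3.15]{KL} and (i), we get
$\GK(\mathcal E/\mathcal P)\le d-1$.

Let $J$ be the preimage of $\mathcal P$ under $\U\to\mathcal E$. Then $\U/J$
embeds in $\mathcal E/\mathcal P$, so $\GK(\U/J)<d$. An endomorphism of $B$ that
factors through a free module acts by zero on $\Tor_1^A(B,X)$. Hence $J$ kills
$\Tor_1^A(B,X)$, as required.
\end{proof}

\section{Harish-Chandra cells and double cells}\label{sec:cells}

In this section we identify a basal element $\Psi$ with the irreducible module
$\Psi(\lambda)$. The operators $\theta_s=1+s$ have non-negative matrices in this
basis. So the basal elements of $\la\pi\ra$ are exactly the composition factors
of the modules $\theta\pi$, where $\theta$ runs over all products of
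wall-crossing functors. In particular $d(\pi')\le d(\pi)$ for each such basal
element $\pi'$, and $d(\cdot)$ is constant on cells.

Fix a Harish-Chandra cell $\CC$, and let $d$ be the value of $d(\cdot)$ on it.
Let $\CC^+\supset\CC$ be the set of basal elements $\pi'\in\la\CC\ra$ with
$d(\pi')=d$. Let $V^+$ be the quotient of $\la\CC\ra$ by the span of the
remaining basal elements. It is a representation of $\WL$ with basis $\CC^+$,
and $V(\CC)$ is a quotient of it. Theorem \ref{thm:cells}(d) amounts to the
equality $\CC^+=\CC$, which we prove last.

\subsection{Maps from left cell representations}

\begin{prop}\label{prop:phi}
Let $\pi\in\CC$ and $I:=\Ann\pi$. The rule $B\mapsto B\otimes_\U\pi$ defines a
homomorphism of $\WL$-representations
\[
 \varphi_\pi\colon V_I\to V^+,
\]
with non-negative matrix and with $\varphi_\pi(e_I)=\pi$. Every $\pi'\in\CC^+$
occurs in $\varphi_\pi(B_w)$ for some basis vector $B_w$ of $V_I$, and then
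$\Ann\pi'=I_w$. In particular $\Ann\pi'$ and $I$ lie in the same set
$\Prim_\CD$.
\end{prop}

\begin{proof}
Let $B\in\sH_I$. By \eqref{eq:cover}, $B\otimes_\U\pi$ is a quotient of the
component of $F\otimes\pi$ of generalized infinitesimal character $\lambda$, for
some finite-dimensional representation $F$ of $\Ad(\g)$. If $\Psi$ is the
coherent family through $\pi$, the class of this component is
\[
 \sum_{w\in\WL}\dim F_{w\lambda-\lambda}\cdot\Psi(w\lambda),
\]
which lies in $\la\CC\ra$. Thus all composition factors of $B\otimes_\U\pi$ lie
in $\la\CC\ra$.

By right exactness and Proposition \ref{prop:tor}, the class of $B\otimes_\U\pi$
in $V^+$ is additive on short exact sequences in $\sH_I$. This gives a linear
map $\CK(\sH_I)\to V^+$, which commutes with all $\theta_s$ by
\eqref{eq:commute}. If the right annihilator $I'$ of $B_w$ strictly contains
$I$, then $I'\pi=\pi$, and so $B_w\otimes_\U\pi=0$. The map therefore descends
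to $V_I$. Its matrix entries are composition multiplicities, and
$(\U/I)\otimes_\U\pi=\pi$.

Let $\pi'\in\CC^+$. It occurs in $\theta\pi=\theta(\U/I)\otimes_\U\pi$ for some
product $\theta$ of wall-crossing functors. As $\theta(\U/I)\in\sH_I$, it occurs
in some $\varphi_\pi(B_w)$ with $I_{w^{-1}}=I$. Then $\Ann\pi'\supset I_w$, and
$d(\U/I_w)=d=d(\pi')$ by \eqref{eq:leftright}. Hence $\Ann\pi'=I_w$.
\end{proof}

Write $\bar\varphi_\pi\colon V_I\to V(\CC)$ for the composite of $\varphi_\pi$
with the quotient map, and put $\CC_I:=\{\pi\in\CC\mid\Ann\pi=I\}$.

\begin{thm}\label{thm:basis}
For every $I\in\Prim_\lambda$, the maps $\bar\varphi_\pi$ with $\pi\in\CC_I$
form a basis of $\Hom_{\WL}(V_I,V(\CC))$.
\end{thm}

\begin{proof}
These maps are linearly independent, because $\bar\varphi_\pi(e_I)=\pi$. Hence
\[
 \sharp\CC_I\le\dim\Hom_{\WL}(V_I,V(\CC))
\]
for all $I\in\Prim_\lambda$. Summing over $I$ and using \eqref{eq:regular}, we
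obtain
\[
 \sharp\CC=\sum_I\sharp\CC_I\le\dim\Hom_{\WL}(\C[\WL],V(\CC))
 =\dim V(\CC)=\sharp\CC .
\]
So each of the inequalities is an equality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cells}(a)]
Let $\sigma$ occur in $V(\CC)$. By \eqref{eq:regular} it occurs in some $V_I$.
Theorem \ref{thm:basis} gives $\CC_I\ne\emptyset$, so $I\in\Prim_\CD$. Now
\eqref{eq:family} gives $\sigma\approx\sigma_\CD$.
\end{proof}

\subsection{The special representation}

\begin{lem}\label{lem:positive}
Let $I\in\Prim_\CD$. There is a linear form $f$ on $V_I$ which is positive on
every basis vector and vanishes on every irreducible subrepresentation not
isomorphic to $\sigma_\CD$.
\end{lem}

\begin{proof}
Write $L(w\lambda)=\sum_{y\in\WL}a_{w,y}M(y\lambda)$ in the Grothendieck group.
For $w\in\CD$ consider the polynomial
\[
 p_w(x,\nu):=\sum_y a_{w,y}\la x,y\nu\ra^m\qquad(x\in\h,\ \nu\in\h^*),
\]
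where $m\ge0$ is the least exponent for which it is nonzero. The following facts
are due to Joseph \cite[Section 5]{Jo} and Barbasch--Vogan
\cite[Section 2]{BV83a}; see \cite[Lemma 3.8 and Proposition 3.22]{BMSZ}.
\begin{itemize}
\item The exponent $m$ is the same for all $w\in\CD$.
\item With $\WL$ acting on the variable $\nu$, the linear map on $V_I$ given by
$B_w\mapsto p_w$ is equivariant, and its image is $\sigma_\CD$-isotypic.
\item $p_w(x,\nu)$ is a nonzero polynomial in $x$ times the Goldie rank
polynomial of $I_w$ in $\nu$. The latter does not vanish at $\lambda$.
\end{itemize}
Choose $x$ such that $\alpha(x)>0$ for all positive roots $\alpha$, and
$p_w(x,\lambda)\ne0$ for all $w\in\CD$. Put $f(B_w):=p_w(x,\lambda)$. Only the
positivity remains to be checked. For $t>0$, the character of $L(w\lambda)$ gives
\[
 \sum_y a_{w,y}e^{t\la x,y\lambda\ra}
 =e^{t\la x,w\lambda\ra}\prod_{\alpha>0}\bigl(1-e^{-t\alpha(x)}\bigr)
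 \sum_\beta\dim L(w\lambda)_{w\lambda-\rho-\beta}\;e^{-t\beta(x)},
\]
where $\beta$ runs over the sums of positive roots. The series converges, being
dominated by that of a Verma module. The left side is
$t^mf(B_w)/m!+O(t^{m+1})$. The right side is $e^{t\la x,w\lambda\ra}$ times a
positive number. Dividing by $t^m$ and letting $t\to0$ shows that $f(B_w)$ is a
non-negative real number. It is nonzero by the choice of $x$.
\end{proof}

Put
\[
 T:=1+\sum_s(1+s)\in\C[\WL],
\]
the sum being over the simple reflections. Let $V$ be either some $V_I$ or a
Harish-Chandra cell representation. By the definition of cells, $T$ acts on $V$
by an irreducible non-negative matrix. By the Perron--Frobenius theorem, its
spectral radius $r(V)$ is an algebraically simple eigenvalue, with positive left
and right eigenvectors. Every nonzero non-negative eigenvector of $T$ has
eigenvalue $r(V)$.

Decompose $V$ into irreducible representations. As $r(V)$ is simple, it is an
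eigenvalue of $T$ on exactly one summand. That summand has multiplicity one in
$V$ and contains the positive eigenvector. We call it the \emph{leading
constituent} of $V$. Let $r_\CD$ be the spectral radius of $T$ on $\sigma_\CD$.

\begin{prop}\label{prop:leading}
Let $V=V_I$ with $I\in\Prim_\CD$, or $V=V(\CC)$ with $\CC$ attached to $\CD$.
Then the leading constituent of $V$ is $\sigma_\CD$, and $r(V)=r_\CD$.
\end{prop}

\begin{proof}
The second assertion follows from the first. Let $u\in V_I$ be a positive
eigenvector. The form of Lemma \ref{lem:positive} has $f(u)>0$, so the leading
constituent of $V_I$ is $\sigma_\CD$.

Now take $\pi\in\CC$ and $I=\Ann\pi$. The map $\bar\varphi_\pi$ is nonzero and
has a non-negative matrix. So $\bar\varphi_\pi(u)$ is a nonzero non-negative
eigenvector of $T$, and it lies in the leading constituent of $V(\CC)$. It also
lies in the image of $\sigma_\CD\subset V_I$. The leading constituent of
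$V(\CC)$ is therefore $\sigma_\CD$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cells}(b) and (c)]
Part (b) holds because a leading constituent has multiplicity one. For
$I\in\Prim_\CD$, the representation $\sigma_\CD$ occurs in both $V_I$ and
$V(\CC)$. Hence $\CC_I\ne\emptyset$ by Theorem \ref{thm:basis}, which is (c).
\end{proof}

\subsection{The order on cells}

\begin{proof}[Proof of Theorem \ref{thm:cells}(d)]
We show that $\CC^+=\CC$. Take $\pi\in\CC$ with annihilator $I$, and a positive
eigenvector $u\in V_I$ of $T$. By Propositions \ref{prop:phi} and
\ref{prop:leading}, the vector $v:=\varphi_\pi(u)\in V^+$ has strictly positive
coordinates and satisfies $Tv=r_\CD v$.

Suppose $\CC^+\ne\CC$. Every element of $\CC^+$ is reached from $\CC$ by
applying $T$ repeatedly in $V^+$. So some $\pi'\in\CC^+\setminus\CC$ occurs in
$T\pi''$ for some $\pi''\in\CC$. Let $\CC'\subset\CC^+$ be the cell of $\pi'$.
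It is attached to $\CD$ by Proposition \ref{prop:phi}.

Let $T'$ be the matrix of $T$ on $V(\CC')$, and let $v'$ be the vector of
$\CC'$-coordinates of $v$. The $\CC'$-coordinates of the equation $Tv=r_\CD v$
read
\[
 T'v'+z=r_\CD v',
\]
where $z$ is the contribution of $\CC^+\setminus\CC'$. The vector $z$ is
non-negative, and it is nonzero because of $\pi''$. By Proposition
\ref{prop:leading}, there is a positive row vector $\ell$ with $\ell T'=r_\CD
\ell$. Multiplying the equation by $\ell$ gives $\ell z=0$, a contradiction.
\end{proof}

\section{Counting irreducible representations}\label{sec:counting}

\begin{proof}[Proof of Theorem \ref{thm:ideal}]
We use the translation principle in the following form
(\cite[Corollary 3.17 and Lemmas 4.6, 4.7]{BMSZ} and
\cite[Corollary 7.3.23]{Vo81}). Let $\nu\in\Lambda$ be dominant. Then
$\Psi\mapsto\Psi(\nu)$ is a bijection from the basal elements that do not vanish
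at $\nu$ onto the irreducible representations of infinitesimal character $\nu$.
Moreover, for $I\in\Prim_\nu$ and $\Psi$ basal,
\[
 \Ann\Psi(\nu)=I\quad\Longleftrightarrow\quad\Ann\Psi(\lambda)=I^\natural .
\]
The first formula of the theorem is thus Theorem \ref{thm:basis} for the ideal
$I^\natural$. The second follows by summing over $\CC$, in view of
\eqref{eq:sumcells}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Let $V_\sfS\subset\CohG$ be the span of the cells attached to those $\CD$ with
$\CO_\CD\subset\sfS$. This is the subrepresentation of coherent families whose
values have complex associated variety in $\sfS$. By a result of Vogan
\cite[Proposition 5.1]{BMSZ},
\[
 \sharp\Irr_{\nu,\sfS}(G)=[1_{W_\nu}:V_\sfS].
\]
By Theorem \ref{thm:cells}(a), all constituents of $V_\sfS$ lie in
$\Irr_\sfS(\WL)$, and no constituent of $\CohG/V_\sfS$ does. So $V_\sfS$ is the
sum of the $\sigma$-isotypic components of $\CohG$ for
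$\sigma\in\Irr_\sfS(\WL)$. The formula follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:unip}]
Apply Theorem \ref{thm:count} with $\sfS$ the associated variety of the maximal
ideal. For $\sigma\in\Irr_\sfS(\WL)$, the multiplicity $[1_{W_\nu}:\sigma]$ is
$1$ if $\sigma\in{}^L\mathscr C_\nu$ and $0$ otherwise. This is due to Lusztig
and Barbasch--Vogan; see \cite[Section 2.2 and Proposition 3.33]{BMSZ}.
\end{proof}

\section{Cell representations and finite groups}\label{sec:structure}

Fix a double cell $\CD$ and a Harish-Chandra cell $\CC$ attached to it. Call a
module or bimodule $X$ \emph{small} if $d(X)<\dim\CO_\CD$. Let $A_\CD$ be the
quotient of $\U$ by the intersection of the ideals in $\Prim_\CD$.

\subsection{The tensor category of a double cell}\label{sec:tensor}
Form the Serre quotient of the category of Harish-Chandra $A_\CD$-bimodules by
the small ones. Let $\sT$ be its full subcategory of semisimple objects. The
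simple objects of $\sT$ are the $B_w$ with $w\in\CD$. Under $\otimes_\U$, the
category $\sT$ is a multi-fusion category, with unit
$\one=\bigoplus_{I\in\Prim_\CD}\U/I$. See \cite[Sections 2.1 and 2.2]{BL}.

For a finite $\Gamma$-set $Y$, let $\Bun_\Gamma(Y\times Y)$ be the category of
$\Gamma$-equivariant finite-dimensional complex vector bundles on $Y\times Y$,
with the convolution product.

\begin{thm}[Bezrukavnikov--Finkelberg--Ostrik \cite{BFO09,BFO12}]\label{thm:BFO}
If $\lambda$ is rational and $\CD$ is not exceptional, there are a finite
$\Gamma$-set $Y$ and a tensor equivalence $\sT\simeq\Bun_\Gamma(Y\times Y)$,
where $\Gamma$ is Lusztig's finite group.
\end{thm}

In \cite{BFO12}, $\sT$ is identified with the truncated convolution category
whose monodromy is given by $\Lambda$, and that category is computed in
\cite{BFO09}. We apply these results to the adjoint group, for which the
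stabilizer of the monodromy is the reflection group $\WL$. For integral
$\lambda$, see also \cite{LO,Os14b}.

From now on we assume the hypotheses of the theorem and fix such an equivalence.
The simple summands $\U/I$ of $\one$ correspond to the $\Gamma$-orbits on $Y$,
which we denote by $Y_I$.

We next relate the algebra $\CK(\sT)$ to $\WL$. As a vector space,
$\CK(\sT)=\bigoplus_{I\in\Prim_\CD}V_I$, so it carries an action of $\WL$. We
claim that
\begin{equation}\label{eq:assoc}
 w(b\cdot m)=(wb)\cdot m\qquad(w\in\WL,\ b,m\in\CK(\sT)).
\end{equation}
We may take $m$ to be a simple bimodule, with left annihilator $I$. Then
$b\mapsto b\cdot m$ vanishes on $V_{I'}$ for $I'\ne I$, since $I'm=m$. On $V_I$
it is equivariant by Proposition \ref{prop:tor} and \eqref{eq:commute}. This
proves the claim.

By \eqref{eq:assoc}, $\iota(w):=w\one$ defines an algebra homomorphism
$\iota\colon\C[\WL]\to\CK(\sT)$, and $w$ acts on $\CK(\sT)$ as left
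multiplication by $\iota(w)$. By \eqref{eq:family}, the image of $\iota$ has
dimension $\sum_{\sigma\approx\sigma_\CD}(\dim\sigma)^2=\dim\CK(\sT)$. So $\iota$
is onto, and the simple $\CK(\sT)$-modules are the $\sigma\approx\sigma_\CD$.

For $x\in\Gamma$, a bundle $\mathcal B$ on $Y\times Y$ acts on the space
$\C[Y^x]$ of functions on the fixed point set, by the matrix
$(\tr(x,\mathcal B_{y,y'}))_{y,y'\in Y^x}$. By \cite[Section 2]{Lu87}, this gives
an isomorphism of algebras
\[
 \CK(\sT)\cong\bigoplus_x\End_{Z_\Gamma(x)}\C[Y^x],
\]
with $x$ running over the conjugacy classes of $\Gamma$. Hence each
$\sigma\approx\sigma_\CD$ has the form
\begin{equation}\label{eq:label}
 \sigma\cong\Hom_{Z_\Gamma(x)}(\eta,\C[Y^x])
\end{equation}
for a unique conjugacy class of pairs $(x,\eta)$. This is the \emph{label} of
$\sigma$ in Theorem \ref{thm:structure}.

\subsection{The module category of a Harish-Chandra cell}
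Consider the $(\g,K)$-modules of finite length on which $\U$ acts through
$A_\CD$, and whose composition factors are small or lie in $\CC$. Let $\sM$ be
the Serre quotient of this category by the small modules. Its simple objects are
the members of $\CC$.

\begin{lem}
The tensor product over $\U$ makes $\sM$ a module category over $\sT$, and the
action is exact in both variables.
\end{lem}

\begin{proof}
Let $B$ be a Harish-Chandra $A_\CD$-bimodule and let $X$ be a module as above.
The composition factors of $B\otimes_\U X$ are small or lie in $\la\CC\ra$, as in
the proof of Proposition \ref{prop:phi}. By Theorem \ref{thm:cells}(d), they are
small or lie in $\CC$.

If $B$ or $X$ is small, then all $\Tor_i^{A_\CD}(B,X)$ are small. For $B$ small
this is clear. For $X$ small, resolve $B$ by bimodules $F\otimes A_\CD$, using
\eqref{eq:cover}; each $\Tor_i$ is then a subquotient of some $F\otimes X$. It
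follows that tensoring, in either variable, preserves the class of morphisms
with small kernel and cokernel. So the tensor product descends to the quotient
categories, with $A_\CD\cong\one$ acting as the identity. Exactness in $X$
follows from the rigidity of $\sT$, and exactness in $B$ from its
semisimplicity.
\end{proof}

The category $\sM$ is not known to us to be semisimple, and we do not need it to
be. The following lemma suffices.

\begin{lem}\label{lem:ss}
If $B\in\sT$ and $X\in\sM$ is simple, then $B\otimes X$ is semisimple.
\end{lem}

\begin{proof}
The category $\Bun_\Gamma(Y\times Y)$ is Morita equivalent to the category
$\mathrm{Vec}_\Gamma$ of $\Gamma$-graded vector spaces, through the module
category of vector bundles on $Y$ \cite[Section 2.3]{Os14b}. Let $R\in\sT$ be
the internal endomorphism algebra of the trivial line bundle on $Y$. The
$R$-bimodules in $\sT$ then form a tensor category equivalent to
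$\mathrm{Vec}_\Gamma$. In particular, each of them is a direct sum of invertible
bimodules. Every summand of $\one$ acts nontrivially on the trivial line bundle.
So the unit map $\one\to R$ is injective, and it has a retraction $R\to\one$ in
$\sT$.

Let $\sN$ be the abelian category of left $R$-modules in $\sM$. Invertible
$R$-bimodules act on $\sN$ by autoequivalences. Therefore, if $N\in\sN$ is
semisimple and $B\in\sT$, then
\begin{equation}\label{eq:ss}
 R\otimes B\otimes N=(R\otimes B\otimes R)\otimes_RN
 \quad\text{is semisimple in }\sN .
\end{equation}

We claim that a semisimple object $N$ of $\sN$ is semisimple in $\sM$. Let
$Z\subset N$ be a subobject in $\sM$. By \eqref{eq:ss} with $B=\one$, the
inclusion $R\otimes Z\to R\otimes N$ has a retraction. The composite
\[
 N\to R\otimes N\to R\otimes Z\to Z
\]
of the unit map, this retraction, and the map induced by $R\to\one$ restricts to
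the identity on $Z$. This proves the claim.

Finally, let $N$ be a simple quotient of $R\otimes X$ in $\sN$. By adjunction
there is a nonzero map $X\to N$ in $\sM$, which is injective because $X$ is
simple. Then $B\otimes X$ embeds in $R\otimes B\otimes N$. The latter is
semisimple in $\sM$, by \eqref{eq:ss} and the claim.
\end{proof}

Thus the semisimple objects of $\sM$ form a finite semisimple module category
$\sM^{\mathrm{ss}}$ over $\sT$, whose Grothendieck group is $V(\CC)$. By
Proposition \ref{prop:phi} it is indecomposable. The same proposition gives
\eqref{eq:assoc} for $m\in V(\CC)$, so $\WL$ acts on $V(\CC)$ through $\iota$.

\subsection{From module categories to multiplicities}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
We use Ostrik's classification (\cite[Sections 2 and 3]{Os03}; see also
\cite[Section 2.3]{Os14b}). Every indecomposable finite semisimple module
category over $\Bun_\Gamma(Y\times Y)$ is equivalent to the category
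$\Bun_H^\psi(Y)$, for some subgroup $H\subset\Gamma$ and some $2$-cocycle $\psi$
on $H$. An object of $\Bun_H^\psi(Y)$ is a vector bundle $\CF$ on $Y$ with
isomorphisms $a_h\colon\CF_y\to\CF_{hy}$, for $h\in H$, such that
$a_ga_h=\psi(g,h)a_{gh}$. The action is by convolution. Apply this to
$\sM^{\mathrm{ss}}$.

The simple objects of $\Bun_H^\psi(Y)$ correspond to the $H$-conjugacy classes
of pairs $(y,\xi)$, with $y\in Y$ and $\xi$ an irreducible $\psi$-projective
representation of $H_y$. For $\pi\in\CC$ and $I\in\Prim_\CD$, we have
$(\U/I)\otimes_\U\pi\ne0$ exactly when $\Ann\pi=I$. In terms of bundles, this
says that $\pi$ is supported on $Y_I$. This proves (a).

For $h\in H$ and a twisted bundle $\CF$, define $f_h\in\C[Y^h]$ by
$f_h(y):=\tr(a_h,\CF_y)$. If $g\in Z_H(h)$, then $a_ga_ha_g^{-1}=\psi_h(g)a_h$,
and so $f_h(g^{-1}y)=\psi_h(g)f_h(y)$. Thus $f_h$ lies in the
$\psi_h$-eigenspace $\C[Y^h]^{\psi_h}$ of $Z_H(h)$. We obtain a linear map
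\[
 V(\CC)\longrightarrow\bigoplus_h\C[Y^h]^{\psi_h},\qquad \CF\mapsto(f_h)_h,
\]
where $h$ runs over representatives of all conjugacy classes of $H$.

This map is bijective. Indeed, both sides are additive over the $H$-orbits in
$Y$. On the orbit of $y$, bijectivity is the statement that the irreducible
$\psi$-projective characters of $H_y$ form a basis of the $\psi$-twisted class
functions. The map is also $\CK(\sT)$-linear, because
\[
 \tr\bigl(a_h,(\mathcal B*\CF)_y\bigr)
 =\sum_{y'\in Y^h}\tr(h,\mathcal B_{y,y'})\,\tr(a_h,\CF_{y'}).
\]
Finally, as a $\CK(\sT)$-module,
\[
 \C[Y^h]^{\psi_h}\cong\bigoplus_{\eta\in\Irr(Z_\Gamma(h))}
 \Hom_{Z_\Gamma(h)}(\eta,\C[Y^h])^{\oplus[\psi_h:\eta|_{Z_H(h)}]} .
\]
Comparing with \eqref{eq:label} proves (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:classical}]
Here no double cell is exceptional, and $\Gamma$ is an elementary abelian
$2$-group \cite[Chapter 4]{Lu84}. The multiplicity in Theorem
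\ref{thm:structure}(b) is then $1$ if $x\in H$ and $\eta|_H=\psi_x$, and is $0$
otherwise.

Write $Y_I=\Gamma/\Gamma_I$. The group $H$ has $[\Gamma:H\Gamma_I]$ orbits on
$Y_I$, each with stabilizer $H\cap\Gamma_I$. The number of irreducible
$\psi$-projective representations of this stabilizer is the order of the radical
of the alternating form $(g,h)\mapsto\psi_h(g)$ on it. Both numbers are powers
of $2$, so Theorem \ref{thm:structure}(a) completes the proof.
\end{proof}

\begin{remark}
Suppose that $\g$ is simple, $\lambda$ is integral and $\CD$ is exceptional. By
\cite{Os14a}, $\sT$ is then Morita equivalent to the category of
$\mathbb Z/2\mathbb Z$-graded vector spaces with the nontrivial associator. All
simple objects of that category are invertible, so the proof of Lemma
\ref{lem:ss} applies. That category has only one indecomposable semisimple
module category. Hence $\sM^{\mathrm{ss}}\simeq\sT\otimes(\U/I)$, and
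$V(\CC)\cong V_I$, for any $I\in\Prim_\CD$.
\end{remark}

\end{document}
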